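\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{lem}{Lemma}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\La}{\mathfrak{a}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dg}{dg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Convergence of orbital integrals]{Convergence of orbital integrals in good characteristic and for classical groups in characteristic two}
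\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deligne and Ranga Rao proved that all orbital integrals on a reductive group over a local field of characteristic zero converge. In characteristic $p>0$ this is known when $p$ is large compared with the rank, and for general linear and unitary groups. We prove it for every connected reductive group when $p$ is good, and for symplectic, orthogonal and spin groups, including their quaternionic forms, when $p=2$. In particular it holds for the classical groups in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a non-archimedean local field, $\bG$ a reductive group over $F$ and $G=\bG(F)$. For $\gamma\in G$ with centralizer $G_\gamma$, and $f\in C_c(G)$, consider the orbital integral
$$\int_{G/G_\gamma}f(g\gamma g^{-1})\,dg.$$
If $F$ has characteristic zero, then $G_\gamma$ is unimodular and the integral converges absolutely, by a theorem of Deligne and Ranga Rao \cite{RR}. Whether this remains true in characteristic $p>0$ is an open problem. It is true for the inner forms of $GL_n$ (see \cite{DKV,La}). McNinch \cite{Mc} proves it for unipotent $\gamma$ when $p$ is very good, and for arbitrary $\gamma$ when $p-1$ exceeds the semisimple rank. Recently Kim and Park \cite{KP} have settled the case of unitary groups, and they expect their method to extend to the other classical groups when $p\neq2$. In this note we settle the problem for all connected reductive groups in good characteristic, and for the symplectic, orthogonal and spin groups in characteristic $2$.

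Most of the work concerns $p=2$. There the centralizers need not be smooth, and a geometric class can contain uncountably many rational classes, of different dimensions (see section \ref{sec-ex}). Our starting point is the theory of pieces of Lusztig \cite{Lu1,Lu2} and Xue \cite{X}. In that theory the Jacobson--Morozov theorem is replaced by a canonical filtration of the same shape as over $\mathbb{C}$, and a piece is cut out by a condition on the part of degree two. We show that for classical groups the invariant measure on a single rational class is also governed by the part of degree two. To study that part we adapt a device of \cite[4.2]{X}, where an additive quadratic form is written as $\beta(w_*,\cdot)^2$ for a vector $w_*$. Over $F$ one needs two such vectors, since $[F:F^2]=2$. We integrate over them one after the other, and find that the modulus of the parabolic subgroup is just large enough to make up for both.

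Two further ideas are borrowed. The passage from a parabolic subgroup to $G$ in \ref{ssec-end} is that of Ranga Rao. The decomposition of a symmetric form into an alternating form and the square of a linear form, used in \ref{ssec-base}, is the one behind Kato's exotic nilpotent cone \cite{Ka}.

Section 2 contains the main theorem and some reductions. Section 3 deals with classes whose centralizer is smooth, which is enough for good characteristic. In section 4 we construct and estimate a measure on the part of degree two. The case $p=2$ is completed in section 5, and section 6 illustrates it.

We do not solve the problem for all reductive groups. Apart from the classes covered by Proposition \ref{prop-smooth}, the exceptional and trialitarian groups in bad characteristic remain open. So do the symplectic and orthogonal similitudes whose multiplier is not a square, when $p=2$.

\section{Preliminaries and statement of the main theorem}
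\subsection{}\label{ssec-def}
From now on $F$ has characteristic $p>0$ and $\cO$ is its ring of integers. Algebraic groups are written in bold, and their groups of $F$-points in ordinary type. The letter $C$ denotes a positive constant which may change from line to line.

Let a unimodular group $A$ act continuously on a space $X$, both locally compact and second countable. We call $x\in X$ {\em convergent} for $A$ if the orbit $Ax$ carries a nonzero invariant measure $\mu_A$ which is finite on the compact subsets of $X$. Such a measure pulls back to an invariant Radon measure on $A/A_x$. So the condition says that $A_x$ is unimodular and that $\int_{A/A_x}|f(ax)|\,da<\infty$ for all $f\in C_c(X)$. For an element of $G$ the action is conjugation.

\begin{theorem}\label{thm}
Every element of $G$ is convergent in each of the following cases:

{\rm(i)} $\bG$ is connected reductive and $p$ is good for $\bG$;

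{\rm(ii)} $p=2$ and $\bG$ is the symplectic, orthogonal, special orthogonal or spin group of a nondegenerate form over $F$ or over the quaternion division algebra over $F$.
\end{theorem}

The bad primes are $2$ in types $B,C,D$; they are $2,3$ in types $G_2,F_4,E_6,E_7$, and $2,3,5$ in type $E_8$. There are none in type $A$. The groups in (ii) are described in \ref{ssec-forms}. By the classification of simple groups over $F$, the theorem applies in every characteristic to all simply connected semisimple groups without exceptional or trialitarian factors. Part (i) is proved in section \ref{sec-smooth} and part (ii) in section \ref{sec-proof}.

\subsection{}\label{ssec-meas}
Let $A,X,x$ be as in \ref{ssec-def}, and let $B$ be a closed unimodular subgroup of $A$ containing $A_x$. We have

(a) {\em if $x$ is convergent for $A$, then it is convergent for $B$;}

(b) {\em the converse holds if, for each compact $\Omega\subset X$, the set $\{a\mid ax\in\Omega\}$ has relatively compact image in $A/B$.}

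\noindent Both follow from the formula $\mu_A(\Omega)=\int_{A/B}\mu_B(a^{-1}\Omega)\,da$. For (a), apply it to $K\Omega$, where $K$ is a compact neighbourhood of $1$. For (b), the integrand is supported on $KB/B$ for some compact $K$, and is at most $\mu_B(K^{-1}\Omega)$. We also have

(c) {\em if $B'\subset A$ is closed, normal and cocompact, and $B'x$ is locally closed, then $x$ is convergent for $A$ if and only if it is convergent for $B'$.}

\noindent Indeed, $B=B'A_x$ is the inverse image of $B'x$ in $A$. It is a locally closed subgroup, hence closed, and it is unimodular since $B/B'$ is compact. A $B'$-invariant Radon measure on $B'x$ is unique up to a scalar. So $B$ multiplies it by a positive character of $B/B'$, which is trivial. Now use (a) and (b).

We apply (c) only to algebraic actions over $F$. Their rational orbits are locally closed by \cite[6.15 and Appendix]{BZ}.

\subsection{}\label{ssec-red}
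Assume that $\bG$ is connected. We show that

(a) {\em $\gamma\in G$ is convergent if and only if its image $\bar\gamma\in G_{\rm ad}$ is convergent.}

\noindent The image $B'$ of $G$ in $G_{\rm ad}$ is closed, normal and cocompact (see \cite[3.19, 3.20]{BT}). The morphism $\bG\to\bG_{\rm ad}\times\bG/\bG_{\rm der}$ is finite, so on $F$-points it is proper with finite fibres. It maps the class of $\gamma$ onto the product of the $B'$-orbit of $\bar\gamma$ with a point. Hence $\gamma$ is convergent if and only if $\bar\gamma$ is convergent for $B'$, and \ref{ssec-meas}(c) gives (a).

Now let $\bG$ be connected or an orthogonal group. Choose a power $p^i$ such that $s=\gamma^{p^i}$ is semisimple, and put $\bH=Z_\bG(s)$. This is a smooth reductive $F$-group and $G_\gamma\subset H$. The geometric class of $s$ is closed and its orbit map is smooth, so $G/H\to G$, $g\mapsto gsg^{-1}$, is proper. By \ref{ssec-meas}(b),

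(b) {\em if $\gamma$ is convergent in $H$, then it is convergent in $G$.}

\noindent Over $\bar F$, the semisimple part of $\gamma$ has the same centralizer as $s$. Thus, if $\bG$ is connected, then $\gamma\in\bH^\circ(F)$ and the image of $\gamma$ in the adjoint group of $\bH^\circ$ is unipotent. Here and below, unipotent means unipotent over $\bar F$.

\subsection{}\label{ssec-forms}
In this subsection $p=2$. We refer to \cite{Ti,KMRT} for the facts on forms. Let $\DD$ be $F$ or the quaternion division algebra, and let $a\mapsto\bar a$ be respectively the identity or the canonical involution. Vector spaces are finite dimensional right $\DD$-spaces, and $\Hom$ refers to $\DD$-linear maps. Put $\deg W=\dim W$ if $\DD=F$, and $\deg W=2\dim_\DD W$ otherwise. Let $|g|$ be the absolute value of the determinant, or reduced norm, of a linear map $g$. A pair $(g,g')\in GL(W)\times GL(W')$ multiplies Haar measure on $\Hom(W,W')$ by $|g|^{-\deg W'}|g'|^{\deg W}$.

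Sesquilinear forms are linear in the second variable. We write $b^*(v,w)=\overline{b(w,v)}$ and $(b\circ g)(v,w)=b(gv,gw)$. A form $h$ is {\em hermitian} if $h=h^*$, and {\em even} if $h=b+b^*$ for some $b$. For $\DD=F$ these words mean symmetric and alternating. The map $h\mapsto h\circ g$ multiplies Haar measure on the hermitian forms on $W$ by $|g|^{\deg W+1}$, and on the even forms by $|g|^{\deg W-1}$. Nondegenerate even forms are classified by their dimension and satisfy Witt's extension theorem.

The group
$$\EE_0=\{s\in\DD\mid s=\bar s\}/\{a+\bar a\mid a\in\DD\}$$
is a $\DD$-space under $s\cdot a=\bar asa$. Its degree is $2$, because $[F:F^2]=2$. For $h$ hermitian, $v\mapsto h(v,v)$ is a linear map to $\EE_0$. Every linear map arises in this way, and the map is zero exactly when $h$ is even. We fix a quotient $\EE$ of $\EE_0$, equal to $0$, to $\EE_0$, or (if $\DD=F$) to $F/F^2$. We put $e=\deg\EE$ and write $\dg(h)\in\Hom(W,\EE)$ for the map $v\mapsto h(v,v)$.

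For a space $V$ let
$$\cF=\{\text{sesquilinear forms on }V\}/\{h\text{ hermitian}\mid\dg(h)=0\}.$$
This is a finite dimensional $F^2$-space. A class $Q=[b]$ has a {\em polar form} $b+b^*$. We use $\dg$ to identify the classes with zero polar form with $\Hom(V,\EE)$.

Let $Q\in\cF$ have nondegenerate polar form $\beta$. Let $S$ be the isometry group of $\beta$; this is the symplectic group or its quaternionic form. Let $S_Q\subset S$ be the stabilizer of $Q$. If $e=0$, then $S_Q=S$. If $e=2$, then $Q$ is a quadratic form and $S_Q$ is its orthogonal group. If $e=1$, then projection to $V$ identifies the special orthogonal group of the form $b(v,v)+z^2$ on $V\oplus F$ with $S_Q$. Up to a scalar, every nondegenerate quadratic form of odd dimension has this shape.

\section{Classes with smooth centralizer}\label{sec-smooth}
\noindent Here convergence can be checked after a finite extension of $F$, even an inseparable one. So no rationality property of the canonical filtration is needed.

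\subsection{}\label{ssec-desc}
Let $\bX$ be a smooth, geometrically irreducible, locally closed $F$-subvariety of $\bG$, of dimension $d$. Let $\omega$ be a regular $d$-form on $\bX$.

\begin{lem}
Suppose that, for some finite extension $E/F$, the variety $\bX_E$ is dense and open in a smooth $E$-variety $\tilde\bX$, that its inclusion extends to a proper map $\tilde\bX\to\bG_E$, and that $\omega$ is regular on $\tilde\bX$. Then $\bX(F)\cap\Omega$ has finite $|\omega|$-measure for each compact $\Omega\subset G$.
\end{lem}

The inverse image of $\Omega$ in $\tilde\bX(E)$ is compact. Cover it by finitely many compact sets, each inside a Zariski open set with \'etale coordinates $f_1,\dots,f_d$. On such a compact set $\Omega'$ the $f_i$ are bounded and $|\omega|\leq C|df_1\wedge\dots\wedge df_d|$. Write $f_i=\sum_j\epsilon_jf_{ij}$, where $(\epsilon_j)$ is an $F$-basis of $E$ and $f_{ij}\in F(\bX)$. Discard a proper closed subvariety of $\bX$, which has measure zero, so that all $f_{ij}$ are regular. Then on $\bX(F)\cap\Omega'$ the $f_{ij}$ are bounded and
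$$|\omega|\leq C\sum_{j_1,\dots,j_d}|df_{1j_1}\wedge\dots\wedge df_{dj_d}|.$$
On the open set where a summand is nonzero, the map $(f_{1j_1},\dots,f_{dj_d})$ is \'etale, so its fibres have bounded cardinality. It sends $\bX(F)\cap\Omega'$ into a bounded subset of $F^d$. Hence the summand has finite integral, and the lemma is proved.

\subsection{}\label{ssec-pieces}
Let $\bG$ be connected. Let $\delta$ be a cocharacter of $\bG_{\bar F}$ whose conjugacy class corresponds to a weighted Dynkin diagram of the complex group of the same type. It defines a grading $\Lg=\oplus_i\Lg_i$, a parabolic subgroup $\bP$, and normal subgroups $\bU_i$ of $\bP$ with Lie algebras $\Lg_{\geq i}$ $(i\geq1)$. We have $\bU_2/\bU_3=\Lg_2$. For a unipotent $u\in\bG(\bar F)$ consider the condition

(a) {\em for some such $\delta$, the $\bP$-class of $u$ is a dense subset of $\bU_2$, and the centralizer of $u$ in $\bG(\bar F)$ lies in $\bP(\bar F)$.}

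\noindent This holds for every $u$ when $p$ is good. In any characteristic it holds for the dense class in each unipotent piece (see \cite{Pr,Lu1,CP}).

\begin{proposition}\label{prop-smooth}
Let $p$ be arbitrary. Suppose that $\gamma\in G$ has smooth centralizer, and that $\gamma=zu$ over $\bar F$, with $z$ central and $u$ unipotent satisfying {\rm(a)}. Then $\gamma$ is convergent.
\end{proposition}

Let $\bX$ be the geometric class of $\gamma$. Since the centralizer is smooth, (a) identifies $\bX_{\bar F}$ with a dense open subset of $\tilde\bX=\bG\times^{\bP}z\bU_2$. This variety is smooth, and proper over $\bG_{\bar F}$.

We construct an invariant top form on $\tilde\bX$, following the complex case \cite{Hi,Pa}. In characteristic zero, let $\varphi(x)$, for $x\in\Lg_2$, be the Pfaffian of the form $(y,y')\mapsto\kappa(x,[y,y'])$ on $\Lg_{-1}$, where $\kappa$ is the Killing form. This polynomial is nonzero by $\mathfrak{sl}_2$-theory, and $\varphi(lx)=\det(l|\Lg_1)\varphi(x)$ for $l$ in the centralizer of $\delta$. Scale $\varphi$ so that its coefficients in a Chevalley basis are coprime integers. The identity then holds over $\mathbb{Z}$, and the reduction of $\varphi$ modulo $p$ is nonzero. Multiplying a translation invariant top form on $\bU_2$ by $\varphi$, we get a form which $\bP$ multiplies by its determinant on $\Lg_{\geq1}$. This character is inverse to the determinant on $\Lg/\Lg_{\geq0}$. So we obtain a nonzero regular $\bG$-invariant top form on $\tilde\bX$.

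The invariant top forms on $\bX$ therefore make up a line, which is defined over $F$. By Lemma \ref{ssec-desc}, a generator gives an invariant measure on $\bX(F)$ which is finite on compact subsets of $G$. The $G$-class of $\gamma$ is open in $\bX(F)$, because the orbit map is smooth. The proposition follows.

\subsection{}
We prove Theorem \ref{thm}(i). A good prime for $\bG$ is good for the group $\bH^\circ$ of \ref{ssec-red}. The adjoint group of $\bH^\circ$ is a product of Weil restrictions of absolutely simple groups. By \ref{ssec-red} and \ref{ssec-meas}(c), we may therefore replace $F$ by a finite extension and assume that $\bG$ is absolutely simple and adjoint and that $\gamma$ is unipotent.

If $\bG$ is not of type $A$, then $p$ is very good and centralizers are smooth (see \cite[I.5]{SS}). So Proposition \ref{prop-smooth} applies. If $\bG$ is of type $A$, it is the adjoint group of a group $\tilde\bG$ of units, or of unitary similitudes, of a simple algebra. By Hilbert's Theorem 90, $\gamma$ lifts to $\tilde\gamma\in\tilde G$. Over $\bar F$ the group $\tilde\bG$ is $GL_n$ or $GL_n\times GL_1$, so $\tilde\gamma$ has smooth centralizer. We conclude by Proposition \ref{prop-smooth} and \ref{ssec-red}(a).

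\section{The part of degree two}\label{sec-two}
\noindent In the rest of the paper $p=2$, and $\DD,\EE,e$ are as in \ref{ssec-forms}.

\subsection{}\label{ssec-core}
Let $M$ be a space of degree $n$, with a flag $0=K_0\subsetneq K_1\subsetneq\dots\subsetneq K_r=M$. Let $R\subset GL(M)$ be the stabilizer of the flag. A hermitian form $h$ on $M$ is called {\em admissible} if it is nondegenerate on every $K_j$. Let $M^\dagger$ be the space of antilinear forms on $M$. For admissible $h$ define $\lambda_h\in\Hom(M^\dagger,\EE)$ by
$$\lambda_h(h(\cdot,v))=\dg(h)(v),\qquad v\in M.$$

\begin{proposition}\label{prop-core}
Each $R$-orbit of admissible forms carries a nonzero measure $\nu$ such that
$$\nu(Y\circ g)=|g|^{n+1-e}\nu(Y)\qquad(g\in R),$$
and such that $\nu(Y)<\infty$ whenever $h$ and $\lambda_h$ are bounded for $h\in Y$.
\end{proposition}

For $\DD=F$ the proof occupies \ref{ssec-split}--\ref{ssec-fibre}. The quaternion case is treated in \ref{ssec-quat}.

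\subsection{}\label{ssec-split}
Let $\DD=F$ and fix an orbit. Choose $t\notin F^2$ such that $\det(h|K_j)\notin tF^2$ for all $j$. This is possible since $F^\times/F^{\times2}$ is infinite. For $h$ in the orbit there are unique linear forms $l,l'$ with
$$h(v,v)=l(v)^2+t\,l'(v)^2.$$
Put $k=h+t\,l'\otimes l'$, so that $k(v,v)=l(v)^2$. We show that

(a) {\em $k$ is admissible.}

\noindent Let $\partial$ be the derivation of $F$ with $\partial t=1$, and work with Gram matrices on $K_j$. For symmetric matrices we have $\tr(XY)=\sum_iX_{ii}Y_{ii}$. The matrices $\partial h$ and $l'\otimes l'$ have the same diagonal, so
$$\det k=\det h\cdot\big(1+t\tr(h^{-1}\partial h)\big)=\det h+t\,\partial\det h.$$
If $\det h=a^2+tb^2$, the right side is $a^2$. This is nonzero by the choice of $t$, and (a) follows.

Define vectors $z,z',c,c'$ by
$$l=h(z,\cdot)=k(c,\cdot),\qquad l'=h(z',\cdot)=k(c',\cdot).$$
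Then $\lambda_h(\xi)$ is the class of $\xi(z)^2+t\,\xi(z')^2$, and
$$z'=(1+t\,l'(z'))\,c',\qquad z=c+t\,l'(z)\,c'.$$
The scalars $l'(z),l'(z')$ are constant on the orbit, and $1+t\,l'(z')=\det k/\det h\neq0$. The map $h\mapsto(k,c')$ is injective and $R$-equivariant, so we may work with the orbit of $(k,c')$.

Choose a basis $v_1,\dots,v_n$ of $M$ such that $K_j=E_{m_j}$, where $E_m=\mathrm{span}\{v_1,\dots,v_m\}$. Let $\Lambda=\oplus_i\cO v_i$ and let $\|\cdot\|$ be the maximum norm. Let $\Lambda^\vee$ be the dual lattice of $\Lambda$ for $k$. After translating by a scalar in $R$, a set $Y$ as in the proposition satisfies

(b) {\em $k$ is integral on $\Lambda$; moreover $c'\in\Lambda^\vee$ if $e=0$, $\|c'\|\leq C$ if $e=1$, and $\|c\|,\|c'\|\leq C$ if $e=2$.}

\subsection{}\label{ssec-base}
We first construct a measure on the orbit of $k$. Let $M_j$ be the $k$-orthogonal complement of $K_{j-1}$ in $K_j$, and write $c=\sum c_j$ with $c_j\in M_j$. If $c_j=0$, then $k|M_j$ is alternating. Otherwise $k|M_j$ is diagonalizable, and so has an orthonormal basis. Hence, among the admissible forms with $k(v,v)\in F^2$ for all $v$, the orbit of $k$ is determined by the set $\cA=\{j\mid c_j=0\}$.

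Such forms have coordinates $k_{ab}=k(v_a,v_b)$, $a<b$, and $l_i=l(v_i)$. The map $k\mapsto(k+l\otimes l,l)$ carries $\prod dk_{ab}\prod dl_i$ to Haar measure on the pairs consisting of an alternating form and a linear form. So $g\in R$ multiplies this measure by $|g|^n$.

If $k|E_m$ is nondegenerate, let $c^{(m)}\in E_m$ be the vector representing $l|E_m$, and put
$$\pi_m=|\det(k|E_m)|^{1/2},\qquad\rho_m=\max(1,\|c^{(m)}\|),\qquad w_m=\pi_m^{-1}\rho_m^{-1/2}.$$
For $i>m$ let $v_i'$ be the projection of $v_i$ to $E_m^\perp$. Then

(a) $l(v_i')=l_i+k(c^{(m)},v_i)$.

\noindent Take $m=m_{j-1}$. By (a), we may replace the $l_i$ by the coordinates of the forms $l|M_j\in(K_j/K_{j-1})^*$ without changing the measure. An element $g\in R$ acts on the $j$-th of these forms through the automorphism $g_j$ which it induces on $K_j/K_{j-1}$.

The orbit of $k$ is open in the locus where $l|M_j=0$ for all $j\in\cA$. On this locus $g$ multiplies the product measure in the remaining coordinates by $|g|^n\prod_{j\in\cA}|g_j|^{-1}$. Therefore

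(b) {\em the following measure on the orbit of $k$ is multiplied by $|g|^n$ under $g\in R$:}
$$\nu^\flat=\prod_{j\in\cA}\frac{\pi_{m_j}}{\pi_{m_{j-1}}}\ \prod_{a<b}dk_{ab}\ \prod_{j\notin\cA}\ \prod_{m_{j-1}<i\leq m_j}dl_i.$$

\subsection{}\label{ssec-est}
Let $J$ be any set of indices $j\notin\cA$ with $\dim M_j$ even. Put
$$\Phi(k)=\prod_{j\in J}\|c_j\bmod K_{j-1}\|^{-1}.$$

\begin{lem}
The integral of $w_n\Phi$ against $\nu^\flat$, over the forms $k$ which are integral on $\Lambda$, is finite.
\end{lem}

Fix an integral nondegenerate $k|E_m$. We give three estimates, in each of which the new coordinates range over $\cO$. By \ref{ssec-base}(a), when $l_i,k_{1i},\dots,k_{mi}$ are uniformly distributed in $\cO$, the number $l(v_i')$ is uniformly distributed in the ball of radius $\rho_m$ about $0$.

First add one basis vector, and put $y=l(v_{m+1}')$. For $y\neq0$ we have $\pi_{m+1}=\pi_m|y|$ and $c^{(m+1)}=c^{(m)}+y^{-1}v_{m+1}'$. Thus $\rho_{m+1}\geq|y|^{-1}$ and $w_{m+1}\leq\pi_m^{-1}|y|^{-1/2}$. It follows that

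(a) $\int w_{m+1}\leq C\pi_m^{-1}\rho_m^{-1/2}=Cw_m$.

Next add two basis vectors. Put $y_i=l(v'_{m+i})$ for $i=1,2$, and $\zeta=k(v'_{m+1},v'_{m+2})+y_1y_2$. The Gram determinant of $v'_{m+1},v'_{m+2}$ is $\zeta^2$. For $\zeta\neq0$ we have
$$\pi_{m+2}=\pi_m|\zeta|,\qquad c^{(m+2)}=c^{(m)}+\zeta^{-1}(y_2v'_{m+1}+y_1v'_{m+2}).$$
Hence $w_{m+2}\|c^{(m+2)}\bmod E_m\|^{-1}\leq\pi_m^{-1}\max(|y_1|,|y_2|)^{-1}$. The variables $y_1,y_2$ are independent, and $\max(|y_1|,|y_2|)^{-1}$ is integrable on $\cO^2$. So

(b) $\int w_{m+2}\|c^{(m+2)}\bmod E_m\|^{-1}\leq C\pi_m^{-1}\rho_m^{-1}\leq Cw_m$.

Finally let $j\in\cA$ and $m=m_{j-1}$. Then $c^{(m_j)}=c^{(m)}$, so that

(c) $w_{m_j}\pi_{m_j}/\pi_m=w_m$.

Now integrate over the coordinates belonging to the blocks $j=r,r-1,\dots,1$ in turn. The $j$-th factors of $\Phi$ and of the density of $\nu^\flat$ depend only on $k|K_j$. If $j\in\cA$ we use (c). If $j\notin\cA\cup J$ we use (a) repeatedly. If $j\in J$ we first use (b) with $m=m_j-2$, noting that $\|c_j\bmod K_{j-1}\|\geq\|c^{(m+2)}\bmod E_m\|$, and then use (a). In each case the integral of $w_{m_j}$ times the $j$-th factors is at most $Cw_{m_{j-1}}$. Since $w_0=1$, the lemma is proved.

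\subsection{}\label{ssec-fibre}
We now integrate over $c'$. The stabilizer of $k$ in $R$ is the product of the isometry groups of the $M_j$. Put $M_j^0=M_j\cap\ker l$. We show that

(a) {\em each orbit of the isometry group on $M_j$ is a point or an open subset of a coset of $M_j^0$.}

\noindent If $j\in\cA$, the group is $Sp(M_j)$. If $\dim M_j$ is odd, then $M_j$ is the orthogonal sum of $Fc_j$ and $M_j^0$, and the group is $Sp(M_j^0)$. In the remaining case $l(c_j)=0$, the alternating form $k+l\otimes l$ is nondegenerate on $M_j$, and the group is the stabilizer of $c_j$ in its symplectic group. So (a) follows from Witt's theorem. The radical of $k|M_j^0$ is $Fc_j$ in the last case, and zero in the other two.

By (a), the vectors $c'$ lying over a given $k$ form an open subset of a coset of $W=\oplus_{j\in J_0}M_j^0$, where the set $J_0$ depends only on the orbit of $h$. The radical of $k|W$ is $I=\oplus_{j\in J}Fc_j$, with $J\subset J_0$ as in \ref{ssec-est}. It is also the radical of $k|W^\perp$.

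Give $I$ the Haar measure determined by the basis $(c_j)$. Give $M$, $W/I$ and $W^\perp/I$ the measures for which a lattice with Gram determinant $\Delta$ has volume $|\Delta|^{1/2}$. We obtain Haar measures on $W$ and $W^\perp$. Let $\sigma_k$ be the resulting measure on the set of $c'$ over $k$. The family $(\sigma_k)$ is $R$-equivariant. By \ref{ssec-base}(b), the measure
$$d\nu=\pi_n^{1-e}\,d\sigma_k(c')\,d\nu^\flat(k)$$
transforms by $|g|^{n+1-e}$.

Let $k$ be integral on $\Lambda$. An integral lattice in a nondegenerate space has volume at most $1$. Filtering $I$ by the subspaces $I\cap K_j$, we also get $\vol(I\cap\Lambda)\leq\Phi(k)$. Hence
$$\vol(W\cap\Lambda)\leq\Phi(k),\qquad\vol(W^\perp\cap\Lambda)\leq\Phi(k).$$
The lattice $W\cap\Lambda^\vee$ is dual to the image of $\Lambda$ in $M/W^\perp$, and $\vol(\Lambda)=\pi_n$. Therefore, with $C$ constant on the orbit,
$$\vol(W\cap\Lambda^\vee)=C\pi_n^{-1}\vol(W^\perp\cap\Lambda)\leq C\pi_n^{-1}\Phi(k).$$

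Now integrate $\pi_n^{1-e}d\sigma_k$ over a set satisfying \ref{ssec-split}(b). A bounded set meets a bounded number of cosets of $\Lambda$. So the result is at most $C\Phi$ if $e=0$ or $1$, and at most $C\pi_n^{-1}\Phi$ if $e=2$. By Cramer's rule $\rho_n\leq\pi_n^{-2}$, so $w_n\geq1$. If $e=2$, then $\rho_n\leq C$, so $\pi_n^{-1}\leq Cw_n$. Thus in all cases the result is at most $Cw_n\Phi$. By Lemma \ref{ssec-est}, Proposition \ref{prop-core} holds for $\DD=F$.

\subsection{}\label{ssec-quat}
Let $\DD$ be the quaternion algebra, so that $e$ is $0$ or $2$. Choose $\theta=\bar\theta\notin F$. There is a unique linear form $l$ with $h(v,v)\equiv\overline{l(v)}\,\theta\,l(v)$ modulo $F$. The form
$$k(v,w)=h(v,w)+\overline{l(v)}\,\theta\,l(w)$$
is even. If $l|K_j=h(z_j,\cdot)$ with $z_j\in K_j$, then $k|K_j$ is degenerate only when $\theta\,h(z_j,z_j)=1$. Adding a suitable element of $F$ to $\theta$, which does not change $l$, we may assume that $k$ is admissible.

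Define $c$ by $l=k(c,\cdot)$. Then $z_r=ca$, where $a\in\DD^\times$ is constant on the orbit. For $e=2$ we have $\lambda_h(\xi)=\theta\cdot\xi(z_r)$, so $\lambda_h$ is bounded exactly when $c$ is. We work with the orbit of $(k,c)$. The orbit of $k$ is open in the space of even forms.

Let $M=\oplus M_j$ and $c=\sum c_j$ be the $k$-orthogonal decompositions given by the flag. Put $J=\{j\mid c_j\neq0\}$ and $W=\oplus_{j\in J}M_j$. The function $q(v)=k(v,v)$ is a quadratic form over $F$, whose polar form $B$ is alternating and nondegenerate on each $M_j$. Give $M$ and $W$ the Haar measures for which $B$-self-dual $\cO$-lattices have volume $1$.

By Witt's theorem, the vectors $c$ over a given $k$ are the points, with all components nonzero, of one fibre of
$$\mathbf{q}:W\to F^J,\qquad(v_j)\mapsto(q(v_j)).$$
At these points $\mathbf{q}$ is a submersion. Let $\sigma_k$ be the quotient of the Haar measures of $W$ and $F^J$ on this set. We show that

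(a) {\em $\sigma_k(v+\Lambda_0)\leq C$ for all $v\in M$ and all $B$-integral lattices $\Lambda_0\subset M$, with $C$ independent of $k$.}

\noindent The set $W\cap(v+\Lambda_0)$ lies in a coset $Y_1$ of a self-dual lattice $\Lambda_1\subset W$. Let $\psi$ be a character of $F$ of conductor $\cO$, and let $\tau\in F^J$ act on $W$ by the scalar $\tau_j$ on $M_j$. Then
$$\Big|\int_{Y_1}\psi\Big(\sum_j\tau_jq(v_j)\Big)dv\Big|^2\leq\vol\{z\in\Lambda_1\mid\tau z\in\Lambda_1\}\leq\prod_j\max(1,|\tau_j|)^{-\dim_FM_j}.$$
The first inequality comes from expanding the square. The second comes from passing to the graded lattices for the flag. Since $\dim_FM_j\geq4$, the Fourier transform of $\mathbf{q}_*(1_{Y_1}dv)$ is bounded by a fixed integrable function. So this measure has a density bounded by a constant $C$. For a compact open subset of $Y_1$ on which $\mathbf{q}$ is a submersion, the corresponding density is continuous and equals the volume of the fibre. These volumes are therefore at most $C$, and (a) follows.

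Fix an $\cO$-lattice $\Lambda\subset M$ and put $\pi=\vol(\Lambda)^{1/2}$. This function of $k$ is multiplied by $|g|$ under $g$. So
$$d\nu=\pi^{2-e}\,d\sigma_k(c)\,dk$$
transforms by $|g|^{n+1-e}$. As before we may assume that $B$ is integral on $\Lambda$, and that $c$ is bounded (if $e=2$) or lies in the $B$-dual lattice $\Lambda^\vee$ (if $e=0$). In the first case (a) applies at once. In the second, $\Lambda^\vee$ is a union of $\pi^{-2}$ cosets of a self-dual lattice, and (a) applies again. Since $k$ ranges over a bounded set, the proof of Proposition \ref{prop-core} is complete.

\section{Proof of Theorem \ref{thm}(ii)}\label{sec-proof}
\subsection{}
By \ref{ssec-red}(a) and \ref{ssec-meas}(c), it is enough to treat the groups $G=S_Q$ of \ref{ssec-forms}. Let $s$ and $H$ be as in \ref{ssec-red}(b). The natural module is the orthogonal sum of $\ker(s-1)$ and the image of $s-1$. On the second summand no eigenvalue of $s$ equals its inverse. Hence $H=H_1\times H_2$, where $H_1$ is a group of the same kind as $G$ and $\bH_2$ is a form of a product of general linear groups. The component of $\gamma$ in $H_2$ is convergent by part (i), and its component in $H_1$ is unipotent. So we may assume that $\gamma=u$ is unipotent.

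The group $S$ acts on $S\times\cF$ by $g(\gamma,Q')=(g\gamma g^{-1},Q'\circ g^{-1})$. By \ref{ssec-meas}(a), applied to $S_Q\subset S$, the theorem is a consequence of the following statement.

\begin{proposition}\label{prop-pair}
If $u\in S_Q$ is unipotent, then $(u,Q)$ is convergent for $S$.
\end{proposition}

\subsection{}\label{ssec-filt}
Put $N=u-1$. There is a unique filtration $(V^{\geq a})_{a\in\mathbb{Z}}$ of $V$ such that $NV^{\geq a}\subset V^{\geq a+2}$ and such that, for $a\geq0$, $N^a$ induces an isomorphism from the graded piece of degree $-a$ to that of degree $a$. For the symplectic group this is the filtration of \cite{Lu1}. If $v$ generates a Jordan block of size $d$, then $N^iv$ has degree $2i-d+1$. Hence $NV^{\geq a}=V^{\geq a+2}$ for $a\geq-1$, and every endomorphism commuting with $u$ preserves the filtration. The adjoint of $N$ is $u^{-1}N$, so uniqueness gives $(V^{\geq a})^\perp=V^{\geq1-a}$.

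Choose a splitting $V=\oplus V^a$ with $\beta(V^a,V^b)=0$ for $a+b\neq0$, and put $f_a=\deg V^a$. Let $P\subset S$ be the stabilizer of the filtration and $L$ that of the grading. For $g\in L$ put $g_a=g|V^a$; then $|g_{-a}|=|g_a|^{-1}$. For $i\geq1$ let $U_i$ be the group of $g\in S$ such that $g-1$ raises the filtration by $i$, and put $\Lg_i=U_i/U_{i+1}$. Let $\delta_P(g)$ be the factor by which conjugation by $g\in P$ multiplies Haar measure on $U_1$.

Put $M=V^{-1}$ and $n=f_1$, and identify $V^1$ with $M^\dagger$ by means of $\beta$. An element $x\in\Lg_2$ is a self-adjoint map of degree $2$. It is the same thing as a pair $(x',h_x)$, where
$$x'\in\cC=\bigoplus_{a\geq0}\Hom(V^{-a-2},V^{-a})$$
and $h_x(v,w)=\beta(v,xw)$ is a hermitian form on $M$.

For $\gamma=1+N'$ and any $Q'\in\cF$ with polar form $\beta$ we have

(a) $Q'\circ\gamma-Q'=[\beta(\cdot,N'\cdot)]+Q'\circ N'$.

\noindent Suppose that $\gamma\in U_2$ has image $x\in\Lg_2$ and that $Q'|V^{\geq2}=0$. Since $V^{\geq1}$ is isotropic for $\beta$, the form $Q'$ induces a linear map $\lambda\in\Hom(V^1,\EE)$. By (a), the restriction of $Q'\circ\gamma-Q'$ to $V^{\geq-1}$ is zero if and only if $(x,\lambda)$ lies in
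$$\cB=\{(x,\lambda)\in\Lg_2\times\Hom(V^1,\EE)\mid\lambda\circ x|M=\dg(h_x)\}.$$
Let $\cY^+$ be the set of all such pairs $(\gamma,Q')$ with $(x,\lambda)\in\cB$. Let $\cY\subset\cY^+$ be the subset where $Q'\circ\gamma=Q'$. Both are closed and $P$-stable in $S\times\cF$. The projection $\cY^+\to\cB$ is $P$-equivariant, with $P$ acting on $\cB$ through $L$.

Apply (a) to $(u,Q)$ and restrict to $V^{\geq0}$. We find that $Q$ vanishes on $NV^{\geq0}=V^{\geq2}$. Thus $(u,Q)\in\cY$. Let $(x_0,\lambda_0)$ be its image in $\cB$.

\subsection{}\label{ssec-nu}
We show that

(a) {\em there is a nonzero Radon measure $\nu_\cB$ on $\cB$, carried by the $L$-orbit of $(x_0,\lambda_0)$, such that}
$$\nu_\cB(gY)=|\det(g|\Lg_1)|\,|\det(g|\Lg_2)|\,|g_1|^{-e}\,\nu_\cB(Y)\qquad(g\in L).$$

The components of $x_0'$ are injective. The subspaces $x_0^iV^{-2i}$ of $V^0$ are nondegenerate for $\beta$. The subspaces $x_0^iV^{-2i-1}$ form a flag in $M$ for which $h_{x_0}$ is admissible, and $\lambda_0=\lambda_{h_{x_0}}$. By Witt's theorem in $V^0$, the $L$-orbit of $x_0'$ is open in $\cC$. The stabilizer of $x_0'$ acts on $M$ through the whole stabilizer $R$ of the flag.

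Proposition \ref{prop-core} gives a Radon measure $\nu$ on the space of pairs $(h,\lambda)$, carried by the $R$-orbit of $(h_{x_0},\lambda_0)$. For $x'=gx_0'$ put $\nu_{x'}=|g_1|^{n+1-e}g_*\nu$. This depends only on the coset $g_{-1}R$. As $GL(M)/R$ is compact, the measures $\nu_{x'}$ are uniformly bounded on each compact set. Hence $\int_{Lx_0'}\nu_{x'}\,dx'$ is a Radon measure on $\cB$. Since $|\det(g|\Lg_2)|=|\det(g|\cC)|\,|g_1|^{n+1}$, it transforms by $|\det(g|\Lg_2)|\,|g_1|^{-e}$.

We have $\Lg_1=\oplus_{a\geq0}\Hom(V^a,V^{a+1})$, so $|\det(g|\Lg_1)|=\prod_{a\geq1}|g_a|^{f_{a-1}-f_{a+1}}$. With respect to fixed bases put
$$\varphi(x)=\prod_{a\geq1}\big|x^a:V^{-a}\to V^a\big|^{(f_{a-1}-f_{a+1})/2}.$$
The exponents are nonnegative, so $\varphi$ is continuous on $\Lg_2$. Moreover $\varphi(x_0)\neq0$ and $\varphi(gx)=|\det(g|\Lg_1)|\varphi(x)$. Multiplying the measure above by $\varphi$ gives (a).

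\subsection{}\label{ssec-m}
We lift $\nu_\cB$ to $\cY$. The map $\cY^+\to\cB$ has a continuous section. Each fibre is the product of a coset of $U_3$ with an affine space under $\Hom(V/V^{\geq1},\EE)$. Using Haar measure on the fibres we obtain a Radon measure $m^+$ on $\cY^+$. By \ref{ssec-nu}(a), an element $g\in P$ multiplies it by $\delta_P(g)|g_1|^{-e}$ times the modulus of $g$ on $\Hom(V/V^{\geq1},\EE)$.

Put $\cW=\Hom(V/V^{\geq-1},\EE)$. Then $\cY$ is the zero fibre of the $P$-equivariant map
$$\phi:\cY^+\to\cW,\qquad\phi(\gamma,Q')=Q'\circ\gamma-Q'.$$
Let $(v_i)$ be a basis of $V^{\geq2}$. For elements $s_i=\bar s_i$ of $\DD$, the map $v\mapsto v+\sum_iv_is_i\beta(v_i,v)$ lies in $U_3$. By \ref{ssec-filt}(a), composing with it adds to $Q'$ the linear map $v\mapsto\sum_is_i\cdot\beta(v_i,v)$. The forms $\beta(v_i,\cdot)$ are a basis of the dual of $V/V^{\geq-1}$. Choosing an $F^2$-linear section of $\{s=\bar s\}\to\EE$, we obtain a continuous homomorphism $\iota:\cW\to U_3$ such that $Q'\circ\iota(w)=Q'+w$ for all $(\gamma,Q')\in\cY^+$. Then
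$$\phi(\iota(w)\gamma,Q')=\phi(\gamma,Q')+w\circ\gamma.$$
Consequently $(w,(\gamma,Q'))\mapsto(\iota(w)\gamma,Q')$ is a homeomorphism $\cW\times\cY\to\cY^+$ over $\cB$. The measure $m^+$ is invariant under $\cW$, so $m^+=dw\times m$ for a Radon measure $m$ on $\cY$. We show that

(a) {\em $m(gY)=\delta_P(g)\,m(Y)$ for $g\in P$.}

\noindent The map $w\mapsto w\circ\gamma$ is unipotent, so it preserves $dw$. Hence $m$ is the weak limit of the measures $\vol(\Lambda)^{-1}1_{\phi^{-1}(\Lambda)}m^+$, as the lattice $\Lambda\subset\cW$ shrinks to $0$. So the factor for $m$ is the factor for $m^+$ divided by the modulus of $g$ on $\cW$. The moduli on $\Hom(V/V^{\geq1},\EE)$ and on $\cW$ differ by the modulus on $\Hom(V^{-1}\oplus V^0,\EE)$, which is $|g_1|^e$. This proves (a).

\subsection{}\label{ssec-lin}
It remains to see that the orbit of $(u,Q)$ has positive measure. We begin with the linearized statement. Let $\La$ be the space of endomorphisms which commute with $u$ and induce zero on the graded pieces of odd degree. Call a $u$-invariant sesquilinear form {\em small} if it equals $\beta(\cdot,a\,\cdot)$ with $a\in\La$. Equivalently, it vanishes on $V^{\geq i}\times V^{\geq-i}$ for all odd $i$. We show that

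(a) {\em every small even form $\beta'$ equals $b+b^*$ for some small $b$.}

This says that an $F$-linear map is onto. By extension of scalars and Morita equivalence we may assume that $\DD=F$. Decompose $V$ into Jordan blocks $V_i$. On $V_i\times V_j$ put $b=\beta'$ if $i<j$, and $b=0$ if $i>j$. This reduces us to one block $V=F[T]/(T+1)^d$, with $u=T$.

Let $f\mapsto\tilde f$ be the involution $T\mapsto T^{-1}$ of this ring, and put $\tau(f)=f+\tilde f$ and $Z=T+T^{-1}$. The invariant bilinear forms are the forms $(f,f')\mapsto\eta(\tilde ff')$ with $\eta$ linear, and $b\mapsto b+b^*$ corresponds to $\eta\mapsto\eta\circ\tau$. For odd $d$ all these forms are small. For even $d$ a form is small exactly when $\eta$ kills the socle $\Sigma=F(T+1)^{d-1}$.

The nonzero elements among the $Z^i$ and $(T+1)Z^i$ form a basis, and
$$\tau(Z^i)=0,\qquad\tau((T+1)Z^i)=Z^{i+1}.$$
So the image of $\tau$ is $ZF[Z]$. Its kernel is $F[Z]$ for odd $d$, and $F[Z]\oplus\Sigma$ for even $d$. Let $\eta'$ correspond to $\beta'$. As $\beta'$ is alternating, $\eta'(1)=0$ and $\eta'\circ\tau=0$, so $\eta'$ kills $F[Z]$. As $\beta'$ is small, $\eta'$ kills all of $\ker\tau$. Hence $\eta'=\eta\circ\tau$, where $\eta$ is prescribed only on $ZF[Z]$. For even $d$ we may therefore take $\eta(\Sigma)=0$. This proves (a).

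Let $\cF_1$ be the space of $u$-invariant elements of $\cF$ whose polar form is small. We show that

(b) {\em the map $\La\to\cF_1$, $a\mapsto[\beta(\cdot,a\,\cdot)]$, is onto.}

\noindent By (a) it suffices to reach the elements with zero polar form. Such an element is a linear map $V/NV\to\EE$. It equals $\dg(h)$ for some hermitian form $h$ on $V/NV$. The pull-back of $h$ to $V$ is $u$-invariant, and it is small since $V^{\geq1}\subset NV$. Thus (b) holds.

\subsection{}\label{ssec-open}
We show that

(a) {\em every $(\gamma,Q')\in\cY$ which lies over $(x_0,\lambda_0)$ and is close enough to $(u,Q)$ belongs to the $S$-orbit of $(u,Q)$.}

Let $\End_{\geq i}$ be the space of endomorphisms of $V$ raising the filtration by $i$. No nonzero endomorphism of negative degree commutes with $x_0$. By duality for the (reduced) trace form, $[\,\cdot\,,x_0]$ maps degree $i$ onto degree $i+2$ for $i\geq-1$. So the map $g\mapsto gug^{-1}$ from $1+\End_{\geq1}$ to $u+\End_{\geq3}$ is a submersion at $1$. We can therefore write $\gamma=gug^{-1}$ with $g\in1+\End_{\geq1}$ close to $1$. Then $Q'\circ g-Q$ lies in $\cF_1$ and is close to $0$.

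The map $\La\to\cF_1$, $a\mapsto Q\circ(1+a)-Q$, is polynomial over the local field $F^2$. Its differential at $0$ is the surjection \ref{ssec-lin}(b). By the implicit function theorem, $Q'\circ g=Q\circ(1+a)$ for some $a\in\La$ close to $0$. The element $g(1+a)^{-1}$ takes $(u,Q)$ to $(\gamma,Q')$. It lies in $S$, since $Q$ and $Q'$ both have polar form $\beta$. This proves (a).

\subsection{}\label{ssec-end}
Let $O$ be the $S$-orbit of $(u,Q)$. By \ref{ssec-open}(a), the subset $\cW\times(O\cap\cY)$ of $\cY^+$ contains a nonempty open subset of the fibre over $(x_0,\lambda_0)$. Since $O\cap\cY$ is $L$-stable, the same is true over every point of the $L$-orbit of $(x_0,\lambda_0)$. So this subset has positive $m^+$-measure, and $m(O\cap\cY)>0$.

Choose a compact open subgroup $K\subset S$ with $S=KP$, and put
$$\mu(f)=\int_K\int_\cY f(gy)\,dm(y)\,dg,\qquad f\in C_c(S\times\cF).$$
This is a Radon measure, since $\cY$ is closed and $m$ is Radon. By \ref{ssec-m}(a), the inner integral, as a function of $g\in S$, transforms by $\delta_P^{-1}$ under right translation by $P$. Integration over $K$ is an $S$-invariant functional on such functions, so $\mu$ is $S$-invariant. Its restriction to $O$ is nonzero. This proves Proposition \ref{prop-pair}, and with it Theorem \ref{thm}.

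\section{Examples}\label{sec-ex}
\noindent Here $p=2$, $\DD=F$, and all Jordan blocks of $u$ have size $2$. Then $V=V^{-1}\oplus V^1$, the flag in $M$ is trivial, and $\nu_\cB$ is the measure $\nu$ of Proposition \ref{prop-core}.

\subsection{}
Let $G=SL_2(F)$. The nontrivial unipotent classes are indexed by $a\in F^\times/F^{\times2}$, an uncountable set. The corresponding orbit consists of the forms $h=ay^2$, $y\in F^\times$, and $\nu=|y|\,dy$. Each orbit has Haar measure zero in $\Lg_2$. So $\nu$ is not given by a density on $\Lg_2$, as it is in \cite{RR}.

\subsection{}
Let $G=Sp_4(F)$, so that $n=2$ and $e=0$. We list three orbits of forms $h$, with $t\notin F^2$:
$$\begin{array}{c|c|c}
h&\nu&\dim G/G_u\\ \hline
\begin{pmatrix}0&z\\z&0\end{pmatrix}&|z|^2\,dz&4\\[10pt]
\begin{pmatrix}y_1^2&z\\z&y_2^2\end{pmatrix},\ (y_1,y_2)\neq0&|z+y_1y_2|\,dy_1\,dy_2\,dz&6\\[10pt]
\begin{pmatrix}1&0\\0&t\end{pmatrix}\circ g&|\det g|\,dg&7
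\end{array}$$
Here $dg$ is additive Haar measure on $2\times2$ matrices, and the last column gives the dimension as an analytic manifold. The second and third classes lie in the same geometric class, which has dimension $6$.

\subsection{}
Let $G=SO_3(F)$, so that $n=1$ and $e=1$. Again $h=ay^2$, but now $\nu=dy$, and $\lambda_h$ is given by the class of $h^{-1}$ in $F/F^2$. If $a\in F^2$, then $\lambda_h=0$ and the identity lies in the closure of the class. If $a\notin F^2$, then a bound on $\lambda_h$ keeps $y$ away from $0$. In that case the class is closed in $G$, although its elements are unipotent.

\end{document}
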